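\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\mathrm d}
\newcommand{\veps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\Nn}{\mathcal N}
\newcommand{\ent}{\mathsf h}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Entropy of eigenfunctions for rough metrics]{Entropy of eigenfunctions for rough metrics of negative curvature}
\author{Claude}
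\date{Autonomous unpublished manuscript}
\keywords{Semiclassical measures, entropy, rough metrics, bounded curvature}
\subjclass[2020]{Primary 58J51. Secondary 35R05, 37D40, 81Q50}

\begin{document}

\begin{abstract}
We study eigenfunctions of the Laplacian on a closed manifold with a rough metric of bounded negative curvature. We show that every semiclassical measure has positive Kolmogorov--Sinai entropy, with a lower bound that depends only on the dimension and the curvature bounds. The result covers all negatively curved $C^{1,1}$ metrics, and it extends a theorem of Anantharaman for smooth metrics. It follows that the eigenfunctions of such a metric cannot concentrate entirely on closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This article shows that the delocalization of eigenfunctions in negative curvature requires only bounds on the curvature, and no continuity or differentiability of it.

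\subsection{Setting}

Let $M$ be a closed connected smooth manifold of dimension $n\geq2$, and let $g$ be a Riemannian metric on $M$ of H\"older class $C^{3/2}$. The second derivatives of $g$ enter the components $R_{jklm}$ of the curvature tensor linearly and with constant coefficients, so this tensor is defined as a distribution. For $\Lambda\geq1$, we call $g$ \emph{$\Lambda$-pinched} if its curvature tensor is in $L^\infty$ and all sectional curvatures lie in $[-\Lambda^2,-1]$ almost everywhere.

Every $C^{1,1}$ metric with curvature bounded above by a negative constant is $\Lambda$-pinched for some $\Lambda$, after scaling. The class also contains the Cheeger--Gromov limits of smooth $\Lambda$-pinched metrics (see \cite{Pe}). The exponent $3/2$ is chosen only for convenience.

A $\Lambda$-pinched metric has a Lipschitz geodesic flow $(\ph_t)_{t\in\R}$ on its unit cosphere bundle $S^*M$. Consider $u_k\in H^2(M)$ and $h_k\downarrow0$ such that
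\begin{equation}\label{eq:eigen}
-h_k^2\Delta u_k=u_k,\qquad \|u_k\|_{L^2(M)}=1.
\end{equation}
A measure $\mu$ is a \emph{semiclassical measure} of this sequence if, along a subsequence,
\begin{equation}\label{eq:measure}
\lb \Op_{h_k}(a)u_k,u_k\rb\to\int a\,\ud\mu\qquad\text{for all }a\in C^\infty_c(T^*M).
\end{equation}
Such a $\mu$ is an invariant probability measure on $S^*M$. We will bound its Kolmogorov--Sinai entropy $\ent(\mu)$, with respect to $\ph_1$, from below.

\subsection{Previous work}

Rudnick and Sarnak \cite{RS} conjectured that, in negative curvature, the only semiclassical measure is the Liouville measure. At the other extreme one may ask whether $\mu$ can be carried by a closed geodesic. Instability of the geodesic does not by itself prevent this \cite{CP}.

For smooth negatively curved metrics, Anantharaman \cite{An} ruled out such concentration by proving that $\ent(\mu)>0$. Explicit bounds were then obtained by Anantharaman and Nonnenmacher \cite{AN}, by Anantharaman, Koch and Nonnenmacher \cite{AKN}, and on surfaces by Rivi\`ere \cite{Ri}. In curvature $-1$ they give $\ent(\mu)\geq\frac{n-1}2$. On smooth negatively curved surfaces, $\mu$ is also known to have full support \cite{DJ,DJN}. We refer to \cite{No} for a recent survey.

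The entropy bounds rest on Egorov's theorem and on a WKB construction, both for times comparable to $\log(1/h)$. These tools use many derivatives of the curvature. By contrast, much of the theory of waves on bounded time intervals needs only two derivatives of the metric. Strichartz and spectral cluster estimates hold for $C^{1,1}$ metrics \cite{Sm98,Ta,Sm06}, and dispersive estimates hold under curvature bounds \cite{CS}. The transport equation for semiclassical measures is valid even for $C^1$ metrics \cite{BDL}.

There is a concrete obstacle to passing from bounded to logarithmic times at this regularity. The part of a $C^{1,1}$ metric that oscillates on scales below $h^{1/2}$ has size $O(h)$. It contributes a term to the generator $h\Delta/2$ that is bounded, but not small. A wave packet can thus change its shape by a fixed amount in each unit of time, in a way that the linearized flow does not describe. To our knowledge it has remained open whether the eigenfunctions of a negatively curved $C^{1,1}$ metric can concentrate on a closed geodesic.

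\subsection{Main result}

The following theorem answers this question.

\begin{theorem}\label{thm:intro}
For all $n\geq2$ and $\Lambda\geq1$ there exist $c_0,c_1>0$ such that the following holds for each $\Lambda$-pinched metric on a closed $n$-dimensional manifold $M$.
\begin{enumerate}
\item\label{it:intro1} Every semiclassical measure $\mu$ satisfies $\ent(\mu)\geq c_0$.
\item\label{it:intro2} Every semiclassical measure gives mass at most $1-c_1$ to the union of the periodic orbits.
\item\label{it:intro3} Let $\Omega\subseteq M$ be open, and suppose that the geodesics that never meet $\Omega$ form a set of topological entropy less than $c_0$. Then there exist $C,\lambda_0>1$ such that, for all $\lambda\geq\lambda_0$ and $u\in H^2(M)$,
\[
\|u\|_{L^2(M)}\leq C\|u\|_{L^2(\Omega)}+C\frac{\log\lambda}{\lambda}\|(\Delta+\lambda^2)u\|_{L^2(M)}.
\]
\end{enumerate}
\end{theorem}

Part \eqref{it:intro1} is contained in Theorem \ref{thm:main}, which also allows for quasimodes. The other parts are Corollaries \ref{cor:periodic} and \ref{cor:control}. For smooth metrics, control from sets as in \eqref{it:intro3} was studied in \cite{AR}.

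Our constant $c_0$ is small, and we do not compute it. For smooth metrics on surfaces, or of nearly constant curvature, the bounds in \cite{AN,AKN,Ri} are better. We do not know whether $\ent(\mu)\geq\frac{n-1}2$ for all $\Lambda$-pinched metrics.

\subsection{An entropy inequality}

Let $(E_j)_j$ be positive operators that sum to the identity, and let $u$ be a unit vector fixed by a unitary operator $U$. We will see that
\[
-\sum_jp_j\log p_j\geq-\frac1N\log\max_{j_1,\dots,j_N}|\lb E_{j_N}U\cdots E_{j_1}Uu,u\rb|,\qquad p_j:=\lb E_ju,u\rb.
\]
This is proved by complex interpolation, like the entropic uncertainty principles of Hirschman \cite{Hi} and Maassen and Uffink \cite{MU}. The use of such principles for eigenfunctions is due to \cite{AN}. In the version above, the left-hand side involves only one step of the dynamics, however large $N$ is. Hence no Egorov theorem for long times is needed. It suffices to bound each product on the right by some positive power of $h$, for $N$ of order $\log(1/h)$.

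\subsection{Decay along a geodesic}

Such a product describes a wave that is forced to follow one geodesic $\gamma$ in the universal cover. We bound it without constructing a parametrix, using two multiplier estimates.

The first shows that a wave evolved forward in time approaches the unstable manifold of $\gamma$, up to distance $h^{1/2}$ in phase space. The multiplier is built from a Busemann function, smoothed at scale $h^{1/2}$ as the coefficients are in \cite{Sm98}. The estimate is akin to the weighted energy estimates of \cite{DR}. The second is a Morawetz estimate \cite{Mo}. It shows that a wave cannot remain within distance $O(h^{1/2})$ of $\gamma$ for long. For smooth hyperbolic trapping, the same scale plays a central role in e.g.\ \cite{NZ}.

Neither estimate gives exponential decay, because the rough metric keeps scattering part of the wave back towards $\gamma$. We control this part by applying the first estimate in both time directions, and by a recursion over distances to $\gamma$ that grow doubly exponentially.

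\subsection{Organization of this article}

Section \ref{sec:prelim} contains background on rough metrics, semiclassical calculus and comparison geometry. The decay estimate on the universal cover is proved in Section \ref{sec:decay}. In Section \ref{sec:entropy} we prove the entropy inequality and deduce Theorem \ref{thm:intro}.

\subsection{Notation and terminology}

An unlabeled norm $\|\cdot\|$ is the $L^2$ norm for the Riemannian measure, or the corresponding operator norm. The metric is extended bilinearly to complex vectors and denoted by a dot, and $\nabla^2$ is the Riemannian Hessian. We fix a smooth nondecreasing $\Theta:\R\to[0,1]$ with $\Theta=0$ on $(-\infty,0]$ and $\Theta=1$ on $[1,\infty)$. Mollification at scale $\ell$ means convolution, in a chart, with $\eta_\ell=\ell^{-n}\eta(\cdot/\ell)$. Here $\eta\in C^\infty_c(\R^n)$ is fixed, even and nonnegative, with integral one. For each metric under consideration we write
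\[
Q:=\tfrac12(-h^2\Delta-1).
\]

\section{Preliminaries}\label{sec:prelim}

This section collects the facts about rough metrics that we need on bounded time intervals, as well as some geometry of the universal cover.

\subsection{The geodesic flow}

Let $g$ be $\Lambda$-pinched, and set $p(x,\xi):=\frac12(|\xi|_g^2-1)$. Its Hamilton vector field $H_p$ has $C^{1/2}$ coefficients. Let $g_\veps$ be obtained by mollifying $g$ at scale $\veps$ in the charts of a finite atlas, and gluing with a partition of unity $(\vartheta_i)_i$. In each chart,
\begin{equation}\label{eq:mollify}
|g_\veps-g|\leq C\veps^{3/2},\qquad|\partial(g_\veps-g)|\leq C\veps^{1/2},\qquad|\partial^2g_\veps|\leq C\veps^{-1/2}.
\end{equation}
We write $p_\veps$, $Q_\veps$ and $\ph^\veps_t$ for the objects associated with $g_\veps$.

\begin{lemma}\label{lem:flow}
The following statements hold as $\veps\to0$.
\begin{enumerate}
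\item The sectional curvatures of $g_\veps$ lie in $[-\Lambda^2-o(1),-1+o(1)]$.
\item The derivatives $d\ph^\veps_t$ are bounded on compact subsets of $\R\times T^*M$, uniformly in $\veps$.
\item The field $H_p$ has a unique flow $\ph_t$, and $\ph_t^\veps\to\ph_t$ locally uniformly. This flow is locally Lipschitz, with Lipschitz constant $O(e^{\Lambda^2|t|})$ on $S^*M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_{i,\veps}$ be the mollification in the $i$-th chart. It converges to $g$ in $C^1$, and $R_{jklm}$ depends on the second derivatives linearly, with constant coefficients. Hence $R(g_\veps)=\sum_i\vartheta_iR(g_{i,\veps})+o(1)$, and $R(g_{i,\veps})=R(g)*\eta_\veps+o(1)$ in the $i$-th chart. This gives (1).

By (1), the Jacobi equation bounds $d\ph_t^\veps$ in the Sasaki metric of $g_\veps$. Over $S^*M$ the bound is $e^{(\Lambda^2+o(1))|t|}$. The Sasaki metric involves only $g_\veps$ and $\partial g_\veps$, so on compact sets it is uniformly equivalent to a fixed metric. This gives (2).

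Integral curves $\zeta$ of $H_p$ exist by Peano's theorem, and they are global because $p$ is conserved. By (2),
\[
\tfrac{\ud}{\ud t}\ph^\veps_{-t}(\zeta(t))=d\ph^\veps_{-t}(H_p-H_{p_\veps})\to0.
\]
So $\zeta(t)=\lim_\veps\ph^\veps_t(\zeta(0))$, and (3) follows.
\end{proof}

\subsection{Semiclassical calculus}

The operator $Q$ is self-adjoint with domain $H^2(M)$, and $\|\psi\|+\|Q\psi\|$ is equivalent to the semiclassical Sobolev norm $\|\psi\|_{H^2_h}$. Set $U(t):=e^{-itQ/h}$.

We use a quantization $\Op=\Op_h$ defined by the smooth structure of $M$, as in \cite[Chapter 14]{Zw}, that sends functions of $x$ to multiplication operators. The density of $g$ is Lipschitz. Using it in place of a smooth density therefore changes adjoints by $O(h)$, and the sharp G\aa rding inequality remains valid.

For $a\in C_c^\infty(T^*M)$, expressing $H_p$ in charts yields a finite sum $H_pa=\sum_lc_la_l$, with $c_l\in C^{1/2}(M)$ and $a_l\in C^\infty_c(T^*M)$. We set $\Op(H_pa):=\sum_lc_l\Op(a_l)$.

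\begin{lemma}\label{lem:calculus}
Let $a,a'\in C^\infty_c(T^*M)$. Then the following statements hold for small $h$ and all $\psi\in H^2(M)$.
\begin{enumerate}
\item\label{it:calc1} $\|(\frac ih[Q,\Op(a)]-\Op(H_pa))\psi\|\leq Ch^{1/2}\|\psi\|_{H^2_h}$.
\item\label{it:calc2} If $a'+H_pa\geq0$, then $\Real\lb(\Op(a')+\Op(H_pa))\psi,\psi\rb\geq-Ch^{1/8}\|\psi\|^2$.
\item\label{it:calc3} If $a=1$ near $S^*M$, then $\|(1-\Op(a))\psi\|\leq C(\|Q\psi\|+h\|\psi\|)$.
\end{enumerate}
In \eqref{it:calc1} and \eqref{it:calc2}, $C$ is uniform for $a,a'$ in bounded subsets of $C_c^\infty(T^*M)$.
\end{lemma}

\begin{proof}
\eqref{it:calc1}: In a chart, $2Q+1=g^{jk}hD_jhD_k+h\beta^khD_k$ with $D_j=-i\partial_j$ and $\beta^k\in C^{1/2}$. If $c\in C^{3/2}$, then Taylor's formula and Schur's test give
\[
[c,\Op(a)]=ih\sum_k(\partial_kc)\Op(\partial_{\xi_k}a)+O(h^{3/2}).
\]
If $c\in C^{1/2}$, they give $[c,\Op(a)]=O(h^{1/2})$. The commutators with $hD_k$ are covered by the smooth calculus.

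\eqref{it:calc2}: Mollifying the $c_l$ at scale $h^{1/4}$ changes both the operator and its symbol by $O(h^{1/8})$. The new symbol belongs to the class $S_{1/4}$, in which composition and the sharp G\aa rding inequality hold with error $O(h^{1/2})$.

\eqref{it:calc3}: Set $\psi_1:=(1-\Op(a))\psi$, and fix a small $\veps>0$. On $\supp(1-a)$, the symbol $p_\veps$ is elliptic uniformly in $\veps$. So, for $h$ small,
\[
\|\psi_1\|_{H^2_h}\leq C\|Q_\veps\psi_1\|+C_\veps h\|\psi\|_{H^2_h}
\]
with $C$ independent of $\veps$. The term $\|(Q-Q_\veps)\psi_1\|\leq C\veps^{1/2}\|\psi_1\|_{H^2_h}$ can be absorbed. Finally, $\|Q\psi_1\|\leq C(\|Q\psi\|+h\|\psi\|)$ by \eqref{it:calc1}.
\end{proof}

\begin{remark}\label{rem:invariant}
Suppose that $\|u_k\|=1$, that $\|Qu_k\|=o(h_k)$, and that \eqref{eq:measure} holds. By \eqref{it:calc3}, $\mu$ is a probability measure on $S^*M$. By \eqref{it:calc1}, $\int H_pa\,\ud\mu=0$ for all $a\in C_c^\infty(T^*M)$. Hence
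\[
\frac{\ud}{\ud t}\int a\circ\ph^\veps_t\,\ud\mu=\int(H_{p_\veps}-H_p)(a\circ\ph_t^\veps)\,\ud\mu\to0
\]
by Lemma \ref{lem:flow}, so $\mu$ is invariant.
\end{remark}

The next lemma is the only substitute for Egorov's theorem that we need.

\begin{lemma}\label{lem:propagation}
Let $m>0$ and $a\in C^\infty_c(T^*M)$. Let $a'\in C^\infty([0,m]\times T^*M)$ be compactly supported or independent of $\xi$, and suppose that $(t,\ph_t\zeta)\notin\supp a'$ for all $t\in[0,m]$ and $\zeta\in\supp a$. Then
\[
\sup_{0\leq t\leq m}\|\Op(a'(t))U(t)\Op(a)\|\leq Ch^{1/16}.
\]
\end{lemma}

\begin{proof}
Let $F\in C_c^\infty(T^*M;[0,1])$ equal $1$ on $\supp a$ and be supported in a small neighborhood of it. Set
\[
q(t,\zeta):=\Theta\big(3F(\ph^\veps_{-t}\zeta)-1+t/m\big).
\]
By Lemma \ref{lem:flow}, we can fix $\veps$ so small that $(\partial_t+H_p)q\geq0$ and $\supp q\cap\supp a'=\emptyset$. Note that $q(0,\cdot)=1$ near $\supp a$.

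Let $\psi(t):=U(t)\Op(a)f$ with $\|f\|=1$. Then $\|\psi(t)\|_{H^2_h}\leq C$. By Lemma \ref{lem:calculus}, the function
\[
t\mapsto\Real\lb(1-\Op(q(t)))\psi(t),\psi(t)\rb
\]
has derivative at most $Ch^{1/8}$, and it is $O(h)$ at $t=0$. Now apply the sharp G\aa rding inequality to $1-q-c|a'|^2$, which is nonnegative for small $c>0$.
\end{proof}

\subsection{Comparison geometry}\label{subsec:geometry}

Let $(X,g)$ be the universal cover of a closed manifold with a \emph{smooth} metric of curvature in $[-\Lambda^2,-1]$. All constants in this subsection depend only on $n$ and $\Lambda$. Let $\gamma:\R\to X$ be a unit speed geodesic, and set $\rho:=d(\cdot,\gamma)$ and
\[
b_-(x):=\lim_{t\to\infty}\big(d(x,\gamma(-t))-t\big),\qquad b_+(x):=\lim_{t\to\infty}\big(t-d(x,\gamma(t))\big).
\]
Then $b_\pm(\gamma(t))=t$. The Busemann functions $b\in\{b_-,-b_+\}$ are $C^2$, and
\begin{equation}\label{eq:busemann}
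|\nabla b|=1,\qquad g-db^2\leq\nabla^2b\leq\Lambda(g-db^2);
\end{equation}
see \cite{HI}. Set $b_0:=b_--b_+$, a convex function that vanishes to second order on $\gamma$. Integrating \eqref{eq:busemann} along geodesics normal to $\gamma$ gives
\begin{equation}\label{eq:b0}
|\nabla\rho\cdot\nabla b_\pm|\leq\Lambda\rho,\qquad0\leq b_0\leq\Lambda\rho^2,\qquad|\nabla b_0|\geq\min(\rho,\tfrac1{2\Lambda}).
\end{equation}
For the last bound, note that the first one implies $\partial_\rho^2b_0\geq1$ for $\rho\leq\frac1{2\Lambda}$.

Riccati comparison \cite{EH} yields $\nabla^2\rho\geq\tanh(\rho)(g-d\rho^2)$ and
\[
(n-2)/\rho\leq\Delta\rho\leq(n-2)\Lambda\coth(\Lambda\rho)+\Lambda\tanh(\Lambda\rho).
\]
So the smooth function $\rho^2/2$ satisfies, for $\rho\leq1$,
\begin{equation}\label{eq:rho}
\nabla^2(\rho^2/2)\geq\tfrac12(d\rho^2+\rho^2g),\qquad\Delta(\rho^2/2)=n-1+O(\rho^2).
\end{equation}

Third derivatives of $b_\pm$ are not controlled by $\Lambda$. We therefore smooth these functions.

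\begin{lemma}\label{lem:smoothing}
Let $b\in\{b_-,-b_+\}$. For small $h$ there exists a $\phi\in C^\infty(X)$ such that
\begin{gather*}
|\phi-b|\leq Ch,\qquad|\nabla\phi-\nabla b|+|\nabla^2\phi(\nabla\phi,\cdot)|\leq Ch^{1/2},\qquad|\nabla\Delta\phi|\leq Ch^{-1/2},\\
g-d\phi^2-Ch^{1/2}g\leq\nabla^2\phi\leq Cg.
\end{gather*}
\end{lemma}

\begin{proof}
There is an $r_0=r_0(n,\Lambda)$ such that each ball of radius $r_0$ carries harmonic coordinates in which $\frac12\leq(g_{jk})\leq2$ and the $g_{jk}$ are bounded in the Zygmund space $C^2_*$; see \cite{JK} and \cite[Section 3]{AKKLT}. In these coordinates $\Delta=g^{jk}\partial_j\partial_k$, and the Christoffel symbols $\Gamma$ are bounded in $C^1_*$. Since $\eta$ is even, $|\Gamma*\eta_\ell-\Gamma|\leq C\ell$.

Cover $X$ by smaller concentric balls, with bounded overlap. Normalizing bump functions of the harmonic coordinates gives a partition of unity $(\vartheta_i)_i$ with $|\nabla\vartheta_i|+|\nabla^2\vartheta_i|+|\nabla\Delta\vartheta_i|\leq C$.

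Let $b_i$ be the mollification of $b$ at scale $\ell:=h^{1/2}$ in the $i$-th chart. There $|\partial^2b|\leq C$, so
\[
|b_i-b|\leq C\ell^2,\qquad|\nabla b_i-\nabla b|\leq C\ell,\qquad|\nabla\Delta b_i|\leq C\ell^{-1}.
\]
Also, $(\Gamma\partial b)*\eta_\ell-\Gamma\partial b_i=O(\ell)$. Hence $\nabla^2b_i=(\nabla^2b)*\eta_\ell+O(\ell)$ componentwise. Since $g$ and $\nabla b$ are Lipschitz in the chart, \eqref{eq:busemann} now gives
\[
g-db^2-C\ell g\leq\nabla^2b_i\leq Cg,\qquad|\nabla^2b_i(\nabla b,\cdot)|\leq C\ell.
\]
Set $\phi:=\sum_i\vartheta_ib_i$. Locally, $\phi=b_k+\sum_i\vartheta_i(b_i-b_k)$ for a fixed $k$. This shows that $\nabla^2\phi=\sum_i\vartheta_i\nabla^2b_i+O(\ell)$ and $\nabla\Delta\phi=O(\ell^{-1})$, and all the claims follow.
\end{proof}

We write $\phi_-$ and $-\phi_+$ for the functions obtained from $b_-$ and $-b_+$. Their derivatives of any positive order are bounded, with bounds that depend on $h$ and on the metric. We use this only to justify integration by parts.

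Finally, we recall the local-to-global principle and the stability theorem for quasi-geodesics, from \cite[Chapter 5]{GH}.

\begin{lemma}\label{lem:quasi}
There exist absolute constants $L_0,D_0\geq1$ with the following property. Let $\omega:[0,T]\to X$ satisfy $|d(\omega(t),\omega(t'))-|t-t'||\leq1$ whenever $|t-t'|\leq L_0$. Then $d(\omega(t),\omega(t'))\geq|t-t'|/D_0-D_0$ for all $t,t'$, and $\omega$ stays within distance $D_0$ of the geodesic segment joining its endpoints.
\end{lemma}

\section{Decay along a geodesic}\label{sec:decay}

In this section we show that a wave on $X$ that is confined to a neighborhood of $\gamma$ loses a power of $h$ in logarithmic time. We keep the notation of Section \ref{subsec:geometry}. The metric is smooth, but no constant depends on derivatives of its curvature.

\subsection{The confined evolution}\label{subsec:evolution}

For a real function $\phi$, set $Z_\phi\psi:=-ih\nabla\psi-\psi\nabla\phi$.

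\begin{definition}\label{def:cutoff}
Let $A\geq1$. An operator $\Pi$ on $L^2(X)$ is an \emph{$A$-cutoff} if $\|\Pi\|\leq1$, and if each $B\in\{\Pi,\Pi^*\}$ preserves $H^2(X)$ and satisfies
\begin{gather*}
\|[Q,B]\psi\|\leq Ah\|\psi\|,\\
\|Z_\phi B\psi\|\leq2\|Z_\phi\psi\|+Ah(1+\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty)\|\psi\|
\end{gather*}
for all $\psi\in H^2(X)$ and all real $\phi\in C^2(X)$.
\end{definition}

Fix $A,D,m\geq1$, a sequence $(\Pi_i)_i$ of $A$-cutoffs, and a Lipschitz function $s:\R\to\R$ with $|s'-1|\leq D/m$. Set
\[
V(t,x):=\Theta\big(d(x,\gamma(s(t)))-D\big).
\]
Then $|\nabla V|+|\Delta V|\leq C$. For $t'\leq t$, let $\U(t,t')$ be the propagator of
\begin{equation}\label{eq:evolution}
\partial_t\psi=-\tfrac ihQ\psi-V\psi,
\end{equation}
where in addition $\Pi_i$ is applied at each time $im\in(t',t]$. The operators $\U(t,t')$ are contractions, and they preserve $H^2(X)$.

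Throughout this section, $C$ and $c$ denote positive constants that depend only on $n$, $\Lambda$ and $D$. The phrase ``for small $h$'' allows for a threshold that also depends on $m$ and $A$. We write $Z_\pm:=Z_{\phi_\pm}$ and
\[
\|\psi\|_\pm:=\|\psi\|+h^{-1/2}\|Z_\pm\psi\|,\qquad\E(\psi):=h^{-1/2}\|Q\psi\|.
\]

\subsection{Contraction towards the unstable manifold}

Our first estimate says that $\|\cdot\|_-$ decays forward in time, and $\|\cdot\|_+$ backward in time, until these norms are comparable to the $L^2$ norm.

\begin{proposition}\label{prop:contraction}
There exist $\alpha,m_1>0$, depending only on $n$, $\Lambda$ and $D$, such that the following holds for $m\geq m_1$ and small $h$. If $0\leq t-t'\leq h^{-1/10}$ and $f\in H^2(X)$, then
\begin{align}
\E(\U(t,t')f)&\leq2\E(f)+h^{1/3}\|f\|,\label{eq:energy}\\
\|\U(t,t')f\|_-&\leq C\big(e^{-\alpha(t-t')}\|f\|_-+\|f\|+\E(f)\big).\label{eq:contraction}
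\end{align}
The same bounds hold for $\U(t,t')^*$, with $\|\cdot\|_+$ in place of $\|\cdot\|_-$.
\end{proposition}

\begin{proof}
Set $\psi(t):=\U(t,t')f$.

\subsubsection*{Energy localization}
Between cutoffs, $Q\psi$ solves \eqref{eq:evolution} with the source term $-[Q,V]\psi$, whose norm is at most $Ch(\|\psi\|+\|Q\psi\|)$. Each cutoff increases $\|Q\psi\|$ by at most $Ah\|f\|$. So Gr\"onwall's inequality gives $\|Q\psi(t)\|\leq2\|Qf\|+CAh^{9/10}\|f\|$, which implies \eqref{eq:energy}.

\subsubsection*{A weighted identity}
Consider an interval without cutoffs. By density we may suppose that $\psi$ lies in every Sobolev space. Write $\phi:=\phi_-$ and $\psi=e^{i\phi/h}v$, so that $|Z_-\psi|=h|\nabla v|$. Then
\begin{equation}\label{eq:v}
\partial_tv+\nabla\phi\cdot\nabla v+(q+V)v=\tfrac{ih}2\Delta v,\qquad q:=\tfrac12\Delta\phi+\tfrac i{2h}(|\nabla\phi|^2-1).
\end{equation}
By Lemma \ref{lem:smoothing}, $|q|+|\nabla q|\leq Ch^{-1/2}$.

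Let $W_0(r):=\frac32+\frac1\pi\arctan r$, and set $W:=W_0(\phi-s(t))$ and $W':=W_0'(\phi-s(t))$. We compute $\frac12\frac{\ud}{\ud t}\int W|\nabla v|^2$ from \eqref{eq:v}. The transport term contributes
\[
-\int W\nabla^2\phi(\nabla v,\nabla\bar v)+\frac12\int(W'|\nabla\phi|^2+W\Delta\phi)|\nabla v|^2.
\]
The term $(q+V)v$ contributes
\[
-\int W(\tfrac12\Delta\phi+V)|\nabla v|^2+O(h^{-1/2}\|v\|\|\nabla v\|).
\]
After integration by parts, the right-hand side of \eqref{eq:v} contributes
\[
-\Real\int W'\big(\tfrac{ih}2\Delta v\big)\nabla\phi\cdot\nabla\bar v.
\]
In this expression we substitute $\frac{ih}2\Delta v=\nabla\phi\cdot\nabla v+qv-\frac ihe^{-i\phi/h}Q\psi$, which follows from \eqref{eq:evolution} and \eqref{eq:v}. Including the time derivative of $W$, we obtain
\begin{equation}\label{eq:identity}
\begin{aligned}
\frac12\frac{\ud}{\ud t}\int W|\nabla v|^2={}&-\int\Big(W\nabla^2\phi(\nabla v,\nabla\bar v)+WV|\nabla v|^2+W'|\nabla\phi\cdot\nabla v|^2\Big)\\
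&+\frac12\int W'(|\nabla\phi|^2-s')|\nabla v|^2\\
&+O\big(h^{-1/2}(\|\psi\|+\E(\psi))\|\nabla v\|\big).
\end{aligned}
\end{equation}

\subsubsection*{Coercivity}
By Lemma \ref{lem:smoothing}, and because $1\leq W\leq2$,
\[
W\nabla^2\phi(\nabla v,\nabla\bar v)\geq|\nabla v|^2-|\nabla\phi\cdot\nabla v|^2-Ch^{1/2}|\nabla v|^2.
\]
At each point either $V=1$, or $|\phi-s(t)|\leq D+2$ and thus $W'\geq c$. In both cases the first integrand in \eqref{eq:identity} is at least $(c-Ch^{1/2})|\nabla v|^2$. The second integrand is at most $C(h^{1/2}+1/m)|\nabla v|^2$.

So there is an $\alpha>0$ such that, for large $m$ and small $h$, the quantity $Y:=(h\int W|\nabla v|^2)^{1/2}$ satisfies
\[
Y'\leq-2\alpha Y+C(\|f\|+\E(f)).
\]
Here we also used \eqref{eq:energy}. Note that $Y$ lies between $h^{-1/2}\|Z_-\psi\|$ and $\sqrt2$ times this quantity. By Definition \ref{def:cutoff}, a cutoff replaces $Y$ by at most $3Y+\|f\|$. If $3e^{-\alpha m}\leq1$, then \eqref{eq:contraction} follows by summing a geometric series.

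\subsubsection*{The adjoint}
If $\chi(t):=\U(T,t)^*f$, then $t\mapsto\overline{\chi(-t)}$ evolves as in Section \ref{subsec:evolution}, with $\gamma(-\cdot)$ and $-s(-\cdot)$ in place of $\gamma$ and $s$. The new cutoffs are the complex conjugates of the $\Pi_i^*$, which are again $A$-cutoffs. The role of $\phi_-$ is played by $-\phi_+$, and $|Z_{-\phi_+}\bar\chi|=|Z_+\chi|$. So the same proof applies.
\end{proof}

\subsection{Escape from the geodesic}

We measure the distance to $\gamma$, in units of $h^{1/2}$, by
\[
\varrho:=(1+|w|^2/h)^{1/2},\qquad\text{where }w:=\nabla\phi_--\nabla\phi_+.
\]
Note that $Z_+\psi-Z_-\psi=\psi w$ and $|w-\nabla b_0|\leq Ch^{1/2}$.

\begin{proposition}\label{prop:escape}
Let $R\geq1$ and $\veps>0$. There exist $t_1,h_0>0$, depending only on $n$, $\Lambda$, $R$ and $\veps$, such that the following holds for $h\leq h_0$. Let $\psi$ be an $H^2$ solution of \eqref{eq:evolution} on an interval $I$ of length $t_1$, with $\|\psi(t)\|_-+\E(\psi(t))\leq1$ on $I$. Then $\|\mathbf 1_{\{\varrho\leq R\}}\psi(t)\|\leq\veps$ for some $t\in I$.
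\end{proposition}

\begin{proof}
By \eqref{eq:b0}, $\{\varrho\leq R\}\subseteq\{\rho\leq R'h^{1/2}\}$ for $R':=R+C$ and small $h$. Let $\sigma\in(0,1)$, and set $L:=R'e^{1/\sigma}$ and $\mathcal T:=\{\rho<Lh^{1/2}\}$. Constants that may depend on $L$ are denoted by $C_L$.

\subsubsection*{Mass in the tube}
Set $G:=\min(b_0-\Lambda L^2h,0)$ and $I_1:=\int G|\psi|^2$. Then $|I_1|\leq C_Lh$. Since $G\leq0$, the term $V$ contributes nonnegatively to $I_1'$. Also, $\nabla b_0\cdot\nabla b_-=\frac12|\nabla b_0|^2$. Hence
\begin{align*}
I_1'&\geq\Real\int_{\{G<0\}}\bar\psi\,\nabla b_0\cdot(Z_-\psi+\psi\nabla\phi_-)\\
&\geq\frac14\int_{\{G<0\}}|\nabla b_0|^2|\psi|^2-Ch.
\end{align*}
By \eqref{eq:b0}, $G<0$ and $|\nabla b_0|\geq\rho$ on $\mathcal T$. So
\begin{equation}\label{eq:tube}
\int_I\int_{\mathcal T}\rho^2|\psi|^2\leq Cht_1+C_Lh.
\end{equation}

\subsubsection*{The Morawetz identity}
Set $a_0(r):=1-\Theta(\sigma\log(r/R'))$. Then $a_0=1$ for $r\leq R'$, $a_0=0$ for $r\geq L$, and $|r^ka_0^{(k)}(r)|\leq C\sigma$ for $1\leq k\leq3$. Let $a:=a_0(\rho/h^{1/2})$, let $F$ be a function of $\rho$ with $\nabla F=a\rho\nabla\rho$, and set
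\[
I_2:=\Real\int\bar\psi\,\nabla F\cdot(-ih\nabla\psi).
\]
By \eqref{eq:b0} and Lemma \ref{lem:smoothing},
\begin{equation}\label{eq:radial}
|h\partial_\rho\psi|\leq|Z_-\psi|+C(\rho+h^{1/2})|\psi|.
\end{equation}
Hence $\|\nabla F\cdot h\nabla\psi\|\leq C_Lh$ and $|I_2|\leq C_Lh$. The usual virial computation gives
\begin{equation}\label{eq:virial}
I_2'=\int\nabla^2F(h\nabla\psi,h\nabla\bar\psi)-\frac{h^2}4\int\Delta F\,\Delta|\psi|^2+O(C_Lh\|V^{1/2}\psi\|).
\end{equation}

For the first term, note that $\nabla^2F=a\nabla^2(\rho^2/2)+(\rho\partial_\rho a)d\rho^2$ and $|h\nabla\psi|^2\geq\frac14|\psi|^2-|Z_-\psi|^2$. By \eqref{eq:rho} and \eqref{eq:radial}, this term is at least
\[
\frac18\int a\big(|h\partial_\rho\psi|^2+\rho^2|\psi|^2\big)-C\sigma h-C\sigma\int_{\mathcal T}\rho^2|\psi|^2-C_Lh^2.
\]
By \eqref{eq:rho} again,
\[
\Delta F=F_0(\rho/h^{1/2})+O(C_Lh),\qquad F_0(r):=(n-1)a_0(r)+ra_0'(r).
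\]
Integration by parts then yields the uncertainty principle
\[
\int a\big(|h\partial_\rho\psi|^2+\rho^2|\psi|^2\big)\geq h\int\Delta F|\psi|^2\geq h\int a|\psi|^2-C\sigma h-C_Lh^2.
\]

In the second term of \eqref{eq:virial}, we move the Laplacian onto $F_0(\rho/h^{1/2})$. This function is constant for $\rho\leq h^{1/2}$, and its Laplacian is $O(\sigma/h)$, so its contribution is $O(\sigma h)$. The remaining part of $\Delta F$ is not differentiated. Instead, we use that
\[
h^2\Delta|\psi|^2=2\big(|Z_-\psi+\psi\nabla\phi_-|^2-|\psi|^2\big)-4\Real(\bar\psi Q\psi)
\]
has $L^1$ norm $O(h^{1/2})$. That part thus contributes $O(C_Lh^{3/2})$.

\subsubsection*{Conclusion}
We have shown that
\[
I_2'\geq\frac h8\int a|\psi|^2-C\sigma h-C\sigma\int_{\mathcal T}\rho^2|\psi|^2-C_Lh^{3/2}-C_Lh\|V^{1/2}\psi\|.
\]
Integrate over $I$, and use \eqref{eq:tube} and the bound $\int_I\|V^{1/2}\psi\|^2\leq\frac12$. For $t_1\geq1$ this gives
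\[
\frac1{t_1}\int_I\int a|\psi|^2\leq C\sigma+C_L(t_1^{-1/2}+h^{1/2}).
\]
The right-hand side is at most $\veps^2$ if we choose first $\sigma$, then $t_1$, and then $h_0$.
\end{proof}

\subsection{Main decay estimate}

For $r\geq1$, set $\theta_r:=1-\Theta(\varrho/r-1)$. Then $\theta_r=1$ where $\varrho\leq r$, and $\theta_r=0$ where $\varrho\geq2r$.

\begin{lemma}\label{lem:localize}
The following statements hold for small $h$, all $r\geq1$ and all $f,\chi\in H^2(X)$.
\begin{enumerate}
\item\label{it:loc1} If $f=0$ on $\{\varrho<r\}$, then $|\lb f,\chi\rb|\leq Cr^{-1}\|f\|_-\|\chi\|_+$.
\item\label{it:loc2} $\|\theta_rf\|_-\leq C\|f\|_-$ and $\E(\theta_rf)\leq\E(f)+Ch^{1/2}\|f\|_-$.
\item\label{it:loc3} $\|\theta_rf\|_+\leq\|\theta_rf\|_-+2r\|\theta_rf\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:loc1}: One has
\[
f\bar\chi\,w=f\,\overline{Z_+\chi}-\bar\chi Z_-f-ih\nabla(f\bar\chi).
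\]
Take the dot product with $w/(h\varrho^2)$, add $\varrho^{-2}f\bar\chi$ to both sides, and integrate. The left-hand side becomes $\lb f,\chi\rb$. On the right, integrate the gradient term by parts, and use that $|w|\leq h^{1/2}\varrho$ and $|\operatorname{div}(w/\varrho^2)|\leq C\varrho^{-2}$.

\eqref{it:loc2}: Lemma \ref{lem:smoothing} gives $|\nabla w|\leq C$, so $|\nabla\varrho|\leq Ch^{-1/2}$. This proves the first bound. Next,
\[
\nabla_{\nabla\phi_-}w=\nabla^2\phi_-(\nabla\phi_-,\cdot)-\nabla^2\phi_+(\nabla\phi_++w,\cdot)=O(h^{1/2}\varrho),
\]
so $|\nabla\phi_-\cdot\nabla\varrho|\leq C\varrho$. By Bochner's formula, $\Delta w=\nabla\Delta(\phi_--\phi_+)+\operatorname{Ric}(w)=O(h^{-1/2})$, so $|\Delta\varrho|\leq C/h$. Therefore
\[
[Q,\theta_r]f=-ih\nabla\theta_r\cdot(Z_-f+f\nabla\phi_-)-\tfrac{h^2}2f\Delta\theta_r
\]
has norm at most $Ch\|f\|_-$.

\eqref{it:loc3}: On the support of $\theta_r$ one has $|w|\leq2rh^{1/2}$.
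\end{proof}

We now combine the two propositions.

\begin{theorem}\label{thm:decay}
There exist $K,\delta_0,m_0>0$, depending only on $n$, $\Lambda$ and $D$, such that the following holds for $m\geq m_0$ and small $h$. Let $K\log(1/h)\leq T\leq h^{-1/10}$, and let $\psi,\chi\in H^2(X)$ satisfy $\|\psi\|,\|\chi\|\leq2$ and $\|Q\psi\|,\|Q\chi\|\leq h^{4/5}$. Then
\[
|\lb\U(T,0)\psi,\chi\rb|\leq Ch^{\delta_0}.
\]
\end{theorem}

\begin{proof}
Let $\alpha$ be as in Proposition \ref{prop:contraction}, and set $K:=2/\alpha$.

\subsubsection*{Reduction steps}
Set $t_-:=\frac1{2\alpha}\log(1/h)$, $t_+:=\frac3{4\alpha}\log(1/h)$ and $\chi(t):=\U(T,t)^*\chi$. Since $\|h\nabla\chi\|^2=\|\chi\|^2+2\lb Q\chi,\chi\rb$, one has $\|\chi\|_+\leq Ch^{-1/2}$. So Proposition \ref{prop:contraction} gives $\|\chi(t)\|_+\leq C$ for $0\leq t\leq t_+$.

For $t\in[t_-,t_+]$, define
\[
\Nn_t(f):=\|f\|_-+e^{\alpha(t_+-t)}\E(f),
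\]
and note that $e^{\alpha(t_+-t)}\leq h^{-1/4}$. By Proposition \ref{prop:contraction} and Lemma \ref{lem:localize} \eqref{it:loc2},
\begin{equation}\label{eq:N}
\Nn_{t'}(\U(t',t)f)\leq C\big(\|f\|+e^{-\alpha(t'-t)}\Nn_t(f)\big),\qquad\Nn_t(\theta_rf)\leq C\Nn_t(f)
\end{equation}
for $t_-\leq t\leq t'\leq t_+$. The same proposition shows that $\Nn_{t_-}(\U(t_-,0)\psi)\leq C$.

For $r\geq1$, set
\[
\beta(t,r):=\sup\big\{|\lb f,\chi(t)\rb|:\ \Nn_t(f)\leq1,\ f=0\text{ on }\{\varrho<r\}\big\}.
\]
For $r=1$ the support condition is void. Hence it suffices to bound $\beta(t_-,1)$ by a power of $h$. By Lemma \ref{lem:localize} \eqref{it:loc1},
\begin{equation}\label{eq:trivial}
\beta(t,r)\leq C/r.
\end{equation}
Below we use that $\lb f,\chi(t)\rb=\lb\U(t',t)f,\chi(t')\rb$ for $t\leq t'$.

\subsubsection*{Waves far from $\gamma$}
Let $r\geq1$ and $\tau:=\alpha^{-1}\log r$, and suppose that $t+3\tau\leq t_+$. Let $f$ be as in the definition of $\beta(t,r)$. Set $t':=t+2\tau$, $f':=\U(t',t)f$ and $\nu:=\|\theta_{r^2}f'\|$. We claim that $\nu\leq C/r$.

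Let $f'':=\theta_{r^2}^2f'$. Then $\|f''\|\leq\nu$, and $\Nn_{t'}(f'')\leq C$ by \eqref{eq:N}. Since $t_+-t'\geq\tau$, it follows that $\E(f'')\leq C/r$. Also, $\|f''\|_+\leq C+2r^2\nu$ by Lemma \ref{lem:localize} \eqref{it:loc3}. Because $e^{-2\alpha\tau}=r^{-2}$, the adjoint estimate in Proposition \ref{prop:contraction} yields
\[
\|\U(t',t)^*f''\|_+\leq C(\nu+r^{-1}).
\]
Now Lemma \ref{lem:localize} \eqref{it:loc1} gives
\[
\nu^2=\lb f,\U(t',t)^*f''\rb\leq Cr^{-1}(\nu+r^{-1}),
\]
which proves the claim.

By the claim and \eqref{eq:N}, $\Nn_{t'+\tau}(\U(t'+\tau,t')\theta_{r^2}f')\leq C/r$. The other part, $(1-\theta_{r^2})f'$, vanishes on $\{\varrho<r^2\}$. We conclude that
\begin{equation}\label{eq:far}
\beta(t,r)\leq C\beta(t+2\tau,r^2)+Cr^{-1}\beta(t+3\tau,1).
\end{equation}

\subsubsection*{Waves near $\gamma$}
Let $R\geq2$, and let $t_1$ be given by Proposition \ref{prop:escape} for the parameters $2R$ and $1/R$. Set $t_2:=\alpha^{-1}\log R$ and $t_3:=2t_1+t_2$. Suppose that $m\geq2t_1$ and $t+t_3\leq t_+$.

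Then $[t,t+2t_1]$ contains an open interval of length $t_1$ without cutoffs. So, if $\Nn_t(f)\leq1$, there is a $t'\in[t,t+2t_1]$ such that $f':=\U(t',t)f$ satisfies $\|\theta_Rf'\|\leq C/R$. Splitting $f'$ as before, and evolving $\theta_Rf'$ for a further time $t_2$, we obtain
\begin{equation}\label{eq:near}
\beta(t,1)\leq C\sup_{t\leq t'\leq t+2t_1}\big(\beta(t',R)+R^{-1}\beta(t'+t_2,1)\big).
\end{equation}
Here $C$ does not depend on $R$.

\subsubsection*{Conclusion}
Set $\kappa:=\min(\alpha/12,1/t_3)$. Let $S$ be the supremum of
\[
e^{\kappa(t_+-t)}r^{1/2}\beta(t,r)
\]
over $t\in[t_-,t_+]$ and $r\in\{1\}\cup[R,\infty)$. It is finite by \eqref{eq:trivial}. We bound this expression in three cases.

If $r\geq R$ and $t+3\tau\leq t_+$, then by \eqref{eq:far} it is at most $CSr^{3\kappa/\alpha-1/2}\leq CSR^{-1/4}$. If $r=1$ and $t+t_3\leq t_+$, then by \eqref{eq:near} it is at most $CSe^{\kappa t_3}R^{-1/2}\leq CSR^{-1/2}$. In all other cases it is at most $C$, by \eqref{eq:trivial}.

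Thus $S\leq\max(C,CSR^{-1/4})$. Fix $R$ so large that $CR^{-1/4}\leq\frac12$. Then $S\leq C$, and
\[
\beta(t_-,1)\leq Ce^{-\kappa(t_+-t_-)}=Ch^{\kappa/(4\alpha)}.
\]
This proves the theorem, with $\delta_0:=\kappa/(4\alpha)$ and $m_0:=\max(m_1,2t_1)$.
\end{proof}

\section{Entropy of semiclassical measures}\label{sec:entropy}

We now return to the closed manifold $M$ and its rough metric, and we prove Theorem \ref{thm:intro}.

\subsection{An entropy inequality}

The following form of the inequality from the introduction applies to almost invariant vectors.

\begin{lemma}\label{lem:entropy}
Let $E_0,\dots,E_J$ be positive operators on a Hilbert space with $\sum_jE_j=1$. Let $U$ be unitary, let $u$ be a unit vector, and suppose that
\[
|\lb E_{j_N}U\cdots E_{j_1}Uu,u\rb|\leq\beta
\]
for all $j_1,\dots,j_N$. Let $q=(q_j)_j$ be a probability vector with positive entries. Then, for $0<x\leq1$,
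\[
1+x\sum_j\lb E_ju,u\rb\log q_j\leq\beta^{x/N}+C_q\big(x^2+N\|Uu-u\|\big),
\]
where $C_q$ depends only on $q$.
\end{lemma}

\begin{proof}
Set $E(z):=\sum_jq_j^zE_j$ and $f(z):=\lb(E(z)U)^Nu,u\rb$. The function $f$ is entire, and bounded on the strip $0\leq\Real z\leq1$. For $y\in\R$, the Cauchy--Schwarz inequality gives
\[
|\lb E(iy)v,v'\rb|\leq\sum_j\lb E_jv,v\rb^{1/2}\lb E_jv',v'\rb^{1/2}\leq\|v\|\|v'\|.
\]
So $|f(iy)|\leq1$. Expanding the product gives $|f(1+iy)|\leq(\sum_jq_j)^N\beta=\beta$. By the three lines theorem, $|f(x/N)|\leq\beta^{x/N}$.

On the other hand, $E(x/N)=1+\frac xNB+O_q(x^2/N^2)$ with $B:=\sum_j(\log q_j)E_j$. Hence
\[
(E(x/N)U)^N=U^N+\frac xN\sum_{i=0}^{N-1}U^iBU^{N-i}+O_q(x^2).
\]
Therefore $f(x/N)=1+x\lb Bu,u\rb+O_q(x^2+N\|Uu-u\|)$.
\end{proof}

\subsection{Products of cutoffs}

In this subsection and the next, we suppose that the curvature of $g$ lies in a compact subinterval of $(-\Lambda^2,-1)$. This can be arranged by replacing $g$ by $g/4$ and $\Lambda$ by $3\Lambda$, which multiplies entropies by $2$. By Lemma \ref{lem:flow}, the smooth metric $g_h$ from \eqref{eq:mollify}, with $\veps=h$, then has curvature in $[-\Lambda^2,-1]$ for small $h$.

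Fix a Riemannian distance $\dist$ on $T^*M$ for which the projection to $(M,g)$ is $1$-Lipschitz. For $\zeta\in S^*M$, set
\[
O(\zeta,m,\veps):=\{\zeta'\in T^*M:\dist(\ph_t\zeta',\ph_t\zeta)<\veps\text{ for all }t\in[0,m]\}.
\]

\begin{proposition}\label{prop:words}
There exist $K,\delta,m_0>0$, depending only on $n$ and $\Lambda$, and an $\veps_0>0$, depending on $g$, such that the following holds for $m\geq m_0$.

For $1\leq j\leq J$, let $\zeta_j\in S^*M$ and $a_j\in C_c^\infty(O(\zeta_j,m,\veps_0);[0,1])$. Suppose that $a_0:=1-\sum_{j\geq1}a_j$ vanishes near $S^*M$. For $0\leq j\leq J$, let $E_j=\Op(a_j)+O(h)$ be contractions. Set $U:=U(m)$ and $N:=\lceil K\log(1/h)/m\rceil$. Then, for small $h$,
\[
|\lb E_{j_N}U\cdots E_{j_1}UE_{j_0}u',u\rb|\leq Ch^\delta
\]
for all $j_0,\dots,j_N$ and all unit vectors $u,u'$ with $\|Qu\|,\|Qu'\|\leq h$.
\end{proposition}

In this statement and its proof, $C$ may depend on $g$, $m$ and the families $(a_j)_j$ and $(E_j)_j$. It does not depend on $h$, $u$, $u'$ or $j_0,\dots,j_N$.

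\begin{proof}
Let $x_j(t)\in M$ be the base point of $\ph_t\zeta_j$. Choose $\veps_0$ so small that each ball of radius $10\veps_0$ is evenly covered by the universal cover $X$, and lies in a chart in which $\frac23\leq(g_{jk})\leq\frac32$. We will shrink $\veps_0$ once more below.

\subsubsection*{The cutoffs}
For $j\geq1$, quantize $a_j$ in such a chart, with a Schwartz kernel that is compactly supported in $B_j\times B_j$, where $B_j:=B(x_j(0),\veps_0)$. After dividing by $1+Ch$, we obtain an operator $\Pi_j=E_j+O(h)$ that is a contraction for both $g$ and $g_h$.

Its kernel is a bounded multiple of $h^{-n}k(x,y,(x-y)/h)$, where $k$ is smooth and is a Schwartz function of the last variable. By Schur's test,
\[
\|[hD_l,\Pi_j]\|\leq Ch,\qquad\|[c,\Pi_j]\|\leq Ch\operatorname{Lip}(c),\qquad\|[Q_h,\Pi_j]\|\leq Ch
\]
for Lipschitz functions $c$. For the last bound one integrates by parts in $y$ and uses that $|\partial g_h|\leq C$ and $h|\partial^2g_h|\leq C$. Taking adjoints gives the same bounds for $\Pi_j^*$.

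Apply the first two bounds to the components $hD_l-\partial_l\phi$ of $Z_\phi$. It follows that the lift of $\Pi_j$ to any one ball above $B_j$ is an $A$-cutoff on $(X,g_h)$, with $A$ independent of $h$.

\subsubsection*{Reduction steps}
Replacing each $E_j$ with $j\geq1$ by $\Pi_j$ changes the product by $O(Nh)$. As long as $j_0,\dots,j_i\geq1$, set
\[
\psi_i:=\Pi_{j_i}U\cdots\Pi_{j_1}U\Pi_{j_0}u'.
\]
By Lemma \ref{lem:calculus} \eqref{it:calc1}, $\|Q\psi_i\|\leq CNh$, so $\|\psi_i\|_{H^2_h}\leq C$.

If some $j_i$ equals $0$, apply Lemma \ref{lem:calculus} \eqref{it:calc3} at the first such index. The product is then $O(Nh)$. If $\ph_m(\supp a_{j_i})\cap\supp a_{j_{i+1}}=\emptyset$ for some $i$, then the product is $O(h^{1/16})$ by Lemma \ref{lem:propagation}. So we may suppose that all $j_i\geq1$, and that
\begin{equation}\label{eq:admissible}
\dist(\ph_m\zeta_{j_i},\zeta_{j_{i+1}})<2\veps_0\qquad(0\leq i<N).
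\end{equation}

\subsubsection*{Choice of the geodesic}
Lift the paths $x_{j_i}$ successively to paths $\omega_i:[0,m]\to X$, in such a way that $\omega_{i+1}(0)$ is within $2\veps_0$ of $\omega_i(m)$. Define $\omega$ on $[0,Nm]$ by $\omega(im+t):=\omega_i(t)$ for $0\leq t<m$.

Let $L_0$ and $D_0$ be as in Lemma \ref{lem:quasi}, let $m\geq L_0$, and let $d$ be the distance of $g_h$. By Lemma \ref{lem:flow}, for small $h$ each $\omega_i$ stays within distance $\frac12$ of a unit speed geodesic of $g_h$. By \eqref{eq:admissible}, the same holds for the restriction of $\omega$ to any interval of length $L_0$, if $\veps_0$ is small in terms of $g$ alone.

Thus Lemma \ref{lem:quasi} applies. It gives a unit speed $g_h$-geodesic $\gamma$ and $s_0,\dots,s_N\in\R$ with $d(\omega(im),\gamma(s_i))\leq D_0$. Then
\[
\big||s_{i+1}-s_i|-m\big|\leq2D_0+2,\qquad|s_{i+2}-s_i|\geq2m/D_0-3D_0.
\]
If $m$ exceeds an absolute constant, then all increments $s_{i+1}-s_i$ have the same sign. After reversing $\gamma$, we may take them to be positive.

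Let $s$ be the piecewise linear function with $s(im)=s_i$, and with slope one outside $[0,Nm]$. Set $D:=2D_0+3$, so that $|s'-1|\leq D/m$. The distance between two geodesics in $X$ is convex, so
\[
d\big(\omega_i(t),\gamma(s(im+t))\big)\leq D_0+2\qquad(0\leq t\leq m,\ 0\leq i<N).
\]
Hence the function $V(im+t,\cdot)$ from Section \ref{subsec:evolution} vanishes on the unit ball around $\omega_i(t)$. Let $\U$ be the propagator from that section on $(X,g_h)$. As its $i$-th cutoff, for $1\leq i\leq N$, we take the lift of $\Pi_{j_i}$ to the ball around $\omega_i(0)$.

\subsubsection*{Lifting the wave}
For each $j\geq1$, choose a $\vartheta_j\in C^\infty([0,m]\times M)$ such that $\vartheta_j(t,\cdot)$ equals $1$ on $B(x_j(t),3\veps_0)$ and is supported in $B(x_j(t),4\veps_0)$. Fix $i<N$ and set $v(t):=\vartheta_{j_i}(t)U(t)\psi_i$.

By Lemma \ref{lem:propagation}, $U(t)\psi_i$ is $O(h^{1/16})$ in $L^2$ near the support of the derivatives of $\vartheta_{j_i}$. By interpolation with the $H^2_h$ bound, it is $O(h^{1/32})$ in $H^1_h$ there. Moreover, $Q-Q_h=O(h^{3/2})$ as a map from $H^2_h$ to $L^2$, by \eqref{eq:mollify}. Therefore
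\[
\|(\partial_t+\tfrac ihQ_h)v(t)\|\leq Ch^{1/32}.
\]
We also have $v(0)=\psi_i$ and $\Pi_{j_{i+1}}v(m)=\psi_{i+1}$, because $B_{j_{i+1}}\subseteq B(x_{j_i}(m),3\veps_0)$.

Lift $v(t)$ to the ball around $\omega_i(t)$, where $V$ vanishes. Let $\tilde\psi_i$ be the lift of $\psi_i$ to the ball around $\omega_i(0)$. Duhamel's formula gives
\[
\|\tilde\psi_{i+1}-\U((i+1)m,im)\tilde\psi_i\|\leq Ch^{1/32}.
\]
Since $\U$ consists of contractions, $\|\tilde\psi_N-\U(Nm,0)\tilde\psi_0\|\leq CNh^{1/32}$.

\subsubsection*{Conclusion}
Let $\tilde u$ be the lift of $\vartheta_{j_N}(0)u$ to the ball around $\omega_N(0)$, where we take $0\leq\vartheta_j\leq1$. Then $\lb\psi_N,u\rb=\lb\tilde\psi_N,\tilde u\rb+O(h)$. For small $h$, both $\tilde\psi_0$ and $\tilde u$ have norm at most $2$, and $\|Q_h\tilde\psi_0\|+\|Q_h\tilde u\|\leq Ch\leq h^{4/5}$.

The constants in Theorem \ref{thm:decay} depend on the metric only through $n$ and $\Lambda$, so that theorem applies to $g_h$. It gives
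\[
|\lb\psi_N,u\rb|\leq Ch^{\delta_0}+CNh^{1/32}.
\]
Since $D$ is an absolute constant, the proposition follows with $\delta:=\min(\delta_0,\frac1{33})$.
\end{proof}

\subsection{Main result for semiclassical measures}

We can now prove the entropy bound.

\begin{theorem}\label{thm:main}
There exists a $c_0=c_0(n,\Lambda)>0$ such that the following holds for each $\Lambda$-pinched metric. Let $h_k\to0$, and let $u_k\in H^2(M)$ be unit vectors with
\[
\|(h_k^2\Delta+1)u_k\|=o\Big(\frac{h_k}{\log(1/h_k)}\Big).
\]
If \eqref{eq:measure} holds, then $\ent(\mu)\geq c_0$.
\end{theorem}

\begin{proof}
Let $K$, $\delta$, $m_0$ and $\veps_0$ be as in Proposition \ref{prop:words}.

\subsubsection*{Choice of the partition}
Let $\mathcal P$ be a finite Borel partition of $S^*M$. Take it so fine that the orbits of two points in the same atom stay within distance $\veps_0/2$ for $0\leq t\leq1$. Fix an integer $m\geq m_0$. Let $P_1,\dots,P_J$ be the nonempty atoms of $\bigvee_{i=0}^{m-1}\ph_{-i}\mathcal P$, and choose $\zeta_j\in P_j$. Then $P_j\subseteq O(\zeta_j,m,\veps_0)$.

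Choose compact sets $P_j'\subseteq P_j$. The open sets $O(\zeta_j,m,\veps_0)\setminus\bigcup_{i\neq j}P_i'$ cover $S^*M$. Let $a_1,\dots,a_J$ be a smooth partition of unity near $S^*M$ that is subordinate to this cover, with compact supports and with $a_0:=1-\sum_{j\geq1}a_j\geq0$. Then $a_j=1$ on $P_j'$. By inner regularity, we can make
\[
p_j:=\int a_j\,\ud\mu
\]
as close to $\mu(P_j)$ as we wish. Note that $p_0=0$.

\subsubsection*{Applying the entropy inequality}
By the sharp G\aa rding inequality, for large $C$ the operators
\[
E_j:=\frac{\frac12(\Op(a_j)+\Op(a_j)^*)+Ch}{1+(J+1)Ch}\qquad(0\leq j\leq J)
\]
are positive. They sum to $1$, they satisfy $E_j=\Op(a_j)+O(h)$, and $\lb E_ju_k,u_k\rb\to p_j$.

Apply Proposition \ref{prop:words} with $h=h_k$, $u=u_k$ and $u'=Uu_k$. It shows that Lemma \ref{lem:entropy} applies, with $N+1$ factors and $\beta=Ch_k^\delta$. As $k\to\infty$,
\[
\beta^{x/(N+1)}\to e^{-x\delta m/K},\qquad N\|Uu_k-u_k\|\leq Nmh_k^{-1}\|Qu_k\|\to0.
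\]
So, for each probability vector $q$ with positive entries and each $x\in(0,1]$,
\[
1+x\sum_jp_j\log q_j\leq e^{-x\delta m/K}+C_qx^2.
\]
Letting $x\to0$ gives $-\sum_jp_j\log q_j\geq\delta m/K$.

\subsubsection*{Conclusion}
Let $q\to p$, and then let $p_j\to\mu(P_j)$. We find that
\[
-\frac1m\sum_j\mu(P_j)\log\mu(P_j)\geq\frac\delta K.
\]
As $m\to\infty$, the left-hand side tends to the entropy of $\mu$ with respect to $\mathcal P$, which is at most $\ent(\mu)$. Undoing the scaling of $g$ proves the theorem.
\end{proof}

\begin{remark}
The regularity of $g$ enters only through $\veps_0$, the threshold for $h$, and the constant $C$ in Proposition \ref{prop:words}. All of these disappear in the limit. This is why $c_0$ depends only on $n$ and $\Lambda$.
\end{remark}

\subsection{Corollaries}

It remains to prove the last two parts of Theorem \ref{thm:intro}. We use standard properties of entropy, for which see \cite[Chapters 7 and 8]{Wa}.

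\begin{corollary}\label{cor:periodic}
Let $\mu$ be as in Theorem \ref{thm:main}, and let $S\subseteq S^*M$ be the union of the periodic orbits. Then
\[
\mu(S)\leq1-\frac{c_0}{(2n-1)\Lambda^2}.
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:flow}, $\ph_t$ has Lipschitz constant $O(e^{\Lambda^2|t|})$ on the $(2n-1)$-dimensional manifold $S^*M$. So every invariant probability measure has entropy at most $(2n-1)\Lambda^2$. Invariant measures carried by $S$ have entropy zero. Since entropy is affine, $c_0\leq(1-\mu(S))(2n-1)\Lambda^2$.
\end{proof}

\begin{corollary}\label{cor:control}
Let $\Omega\subseteq M$ be open, and let $S_\Omega$ consist of those $\zeta\in S^*M$ whose geodesic never meets $\Omega$. Suppose that $S_\Omega$ is empty, or that $\ph_1$ has topological entropy less than $c_0$ on $S_\Omega$. Then the estimate in Theorem \ref{thm:intro} \eqref{it:intro3} holds.
\end{corollary}

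\begin{proof}
Suppose that it fails. Then there exist $\lambda_k\to\infty$ and unit vectors $u_k$ such that
\[
\|u_k\|_{L^2(\Omega)}\to0,\qquad\lambda_k^{-1}\log(\lambda_k)\|(\Delta+\lambda_k^2)u_k\|\to0.
\]
Set $h_k:=1/\lambda_k$, and pass to a subsequence for which \eqref{eq:measure} holds. By Remark \ref{rem:invariant}, $\mu$ is an invariant probability measure. It gives no mass to the part of $S^*M$ above $\Omega$, so it is supported in $S_\Omega$. The variational principle then gives $\ent(\mu)<c_0$, contradicting Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} N.~Anantharaman, Entropy and the localization of eigenfunctions, \emph{Ann. of Math.} 168 (2008), 435--475.

\bibitem{AKN} N.~Anantharaman, H.~Koch and S.~Nonnenmacher, Entropy of eigenfunctions, in \emph{New Trends in Mathematical Physics}, Springer, 2009, 1--22.

\bibitem{AN} N.~Anantharaman and S.~Nonnenmacher, Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold, \emph{Ann. Inst. Fourier} 57 (2007), 2465--2523.

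\bibitem{AR} N.~Anantharaman and G.~Rivi\`ere, Dispersion and controllability for the Schr\"odinger equation on negatively curved manifolds, \emph{Anal. PDE} 5 (2012), 313--338.

\bibitem{AKKLT} M.~Anderson, A.~Katsuda, Y.~Kurylev, M.~Lassas and M.~Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, \emph{Invent. Math.} 158 (2004), 261--321.

\bibitem{BDL} N.~Burq, B.~Dehman and J.~Le Rousseau, Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold, \emph{Anal. PDE} 17 (2024).

\bibitem{CS} Y.~Chen and H.~F.~Smith, Dispersive estimates for the wave equation on Riemannian manifolds of bounded curvature, \emph{Pure Appl. Anal.} 1 (2019), 101--148.

\bibitem{CP} Y.~Colin de Verdi\`ere and B.~Parisse, \'Equilibre instable en r\'egime semi-classique I, \emph{Comm. Partial Differential Equations} 19 (1994), 1535--1563.

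\bibitem{DR} M.~Dafermos and I.~Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010, 421--432.

\bibitem{DJ} S.~Dyatlov and L.~Jin, Semiclassical measures on hyperbolic surfaces have full support, \emph{Acta Math.} 220 (2018), 297--339.

\bibitem{DJN} S.~Dyatlov, L.~Jin and S.~Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, \emph{J. Amer. Math. Soc.} 35 (2022), 361--465.

\bibitem{EH} J.-H.~Eschenburg and E.~Heintze, Comparison theory for Riccati equations, \emph{Manuscripta Math.} 68 (1990), 209--214.

\bibitem{GH} \'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem{HI} E.~Heintze and H.-C.~Im Hof, Geometry of horospheres, \emph{J. Differential Geom.} 12 (1977), 481--491.

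\bibitem{Hi} I.~I.~Hirschman, A note on entropy, \emph{Amer. J. Math.} 79 (1957), 152--156.

\bibitem{JK} J.~Jost and H.~Karcher, Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen, \emph{Manuscripta Math.} 40 (1982), 27--77.

\bibitem{MU} H.~Maassen and J.~B.~M.~Uffink, Generalized entropic uncertainty relations, \emph{Phys. Rev. Lett.} 60 (1988), 1103--1106.

\bibitem{Mo} C.~S.~Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968), 291--296.

\bibitem{No} S.~Nonnenmacher, Quantum ergodicity and semiclassical measures: mathematical results, arXiv:2606.12098.

\bibitem{NZ} S.~Nonnenmacher and M.~Zworski, Decay of correlations for normally hyperbolic trapping, \emph{Invent. Math.} 200 (2015), 345--438.

\bibitem{Pe} S.~Peters, Convergence of Riemannian manifolds, \emph{Compositio Math.} 62 (1987), 3--16.

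\bibitem{Ri} G.~Rivi\`ere, Entropy of semiclassical measures in dimension 2, \emph{Duke Math. J.} 155 (2010), 271--336.

\bibitem{RS} Z.~Rudnick and P.~Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds, \emph{Comm. Math. Phys.} 161 (1994), 195--213.

\bibitem{Sm98} H.~F.~Smith, A parametrix construction for wave equations with $C^{1,1}$ coefficients, \emph{Ann. Inst. Fourier} 48 (1998), 797--835.

\bibitem{Sm06} H.~F.~Smith, Spectral cluster estimates for $C^{1,1}$ metrics, \emph{Amer. J. Math.} 128 (2006), 1069--1103.

\bibitem{Ta} D.~Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients II, \emph{Amer. J. Math.} 123 (2001), 385--423.

\bibitem{Wa} P.~Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

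\end{document}
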